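\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}
\newtheorem{coro}[thma]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\begin{document}

\begin{abstract}
We study the dimer model on an arbitrary doubly periodic bipartite planar graph, in a gaseous phase whose hole in the amoeba shrinks to a point. In the resulting scaling window the height fluctuations converge to the sine-Gordon field at the free fermion point. We also find the asymptotics of the joint characteristic function of the heights of finitely many faces, for all charges with $|\mathrm{Re}\,\alpha|<1/2$. After renormalization it converges to the correlation function of the sine-Gordon vertex operators. For Chhita's model on the square grid all constants are explicit.
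\end{abstract}

\title[Height fluctuations of off-critical periodic dimer models]{Universality of the height fluctuations of off-critical periodic dimer models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A dimer model on a periodic bipartite planar graph defines a random surface. In a liquid phase the surface is rough and has Gaussian fluctuations. In a gaseous phase it is flat and has a finite correlation length. A gaseous phase can disappear as the weights vary, and its correlation length then diverges. Viewing the surface on the scale of this length gives a \emph{scaling window}.

Chhita \cite{Chh} studied one such window on the square grid. He showed that the height fluctuations are not Gaussian and left their distribution open. We determine this distribution for every periodic graph and for every way in which a gaseous phase can shrink to a point. We treat both the averaged height and the heights of individual faces.

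\subsection{Overview of Setup}\label{sec:overview}

Let $G$ be a connected, locally finite bipartite graph, drawn in the plane with straight edges and bounded faces. We assume that $G$ and its colouring are invariant under a lattice $\Gamma$ of covolume one, and that $G/\Gamma$ has a perfect matching. Positive periodic edge weights determine a characteristic polynomial and its amoeba. A bounded component of the complement of the amoeba is called a \emph{hole}. Each hole carries a gaseous Gibbs measure \cite{KOS}.

Our only hypothesis is the following.
\begin{quote}
The weights $\nu_k$ converge to positive weights $\nu_\infty$, and the amoeba of $\nu_k$ has a hole $\cG_k$ that converges to a point in the Hausdorff distance.
\end{quote}
Let $\mu_k$ be the measure of $\cG_k$, with expectation $\E_k$, and define $\e=\e_k$ by
\[
\mathrm{area}(\cG_k)=\pi\e_k^2 .
\]
No relation between $\e_k$ and $|\nu_k-\nu_\infty|$ is assumed. By Lemma \ref{lem:node} the holes are asymptotically elliptic. We apply a fixed linear map of determinant one to the drawing of $G$ so that they are asymptotically round.

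The centred \emph{height function} $h$ is constant on faces. It increases by $\one_e-\mu_k(e)$ across an edge $e$ whose black end is on the left, where $\one_e$ indicates that $e$ is a dimer. On the square grid this is one quarter of the centred height of \cite{Chh}. We fix the additive constant by requiring $h$ to be $\Gamma$-stationary with mean zero, which is possible in a gaseous phase.

Let $\varphi$ be the massless sine-Gordon field on $\R^2$ at the free fermion point, constructed by Bauerschmidt and Webb \cite{BW}, with coupling constant chosen so that the fermions have mass one. Put $\Phi=\varphi/\sqrt\pi$.

\subsection{Results}

\begin{thma}\label{thm:field}
Under $\mu_k$, the field $h(\cdot/\e_k)$ converges in law to $\Phi$ in $H^{-s}_{\rm loc}(\R^2)$, for every $s>0$. For smooth compactly supported test functions of integral zero, all moments converge as well.
\end{thma}

Theorem \ref{thm:field} says nothing about the height of a single face, whose variance diverges. The next theorem describes these heights jointly. Its limit is the Fredholm determinant $\tau$ defined in \eqref{eq:tau}, which does not depend on $G$ or on the weights.

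\begin{thma}\label{thm:electric}
Let $f_1,\dots,f_m$ be faces, and let $y_j^k\in\Gamma$ satisfy $\e_ky_j^k\to x_j$, where $x_1,\dots,x_m$ are distinct. Then
\begin{equation}\label{eq:main}
\e_k^{-\sum_j\alpha_j^2}\;\E_k\prod_{j=1}^m e^{2\pi i\alpha_jh(f_j+y_j^k)}\longrightarrow\tau(x;\alpha)\prod_{j=1}^mC_{f_j}(\alpha_j),
\end{equation}
locally uniformly for complex $\alpha_j$ with $|\mathrm{Re}\,\alpha_j|<1/2$. The function $C_f$ is holomorphic and has no zeros. It depends only on $f$, on $\nu_\infty$ and on the limit point of the holes.

Moreover, $\tau$ is the normalized correlation function of the exponentials of $\Phi$. Precisely, let $\rho\ge0$ be smooth and compactly supported with integral one, and put $\rho_r=r^{-2}\rho(\cdot/r)$. For real $\alpha_j\in(-1/2,1/2)$, as $r\to0$,
\begin{equation}\label{eq:ident}
\E\prod_je^{2\pi i\alpha_j\Phi(\rho_r(\cdot-x_j))}=\big(\tau(x;\alpha)+o(1)\big)\prod_j\E\, e^{2\pi i\alpha_j\Phi(\rho_r(\cdot-x_j))}.
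\end{equation}
\end{thma}

The charges need not sum to zero. The strip cannot be widened: each height takes values in a coset of $\Z$, so the modulus of the expectation in \eqref{eq:main} has period one in each $\alpha_j$.

The \emph{flipped} model $\mu_f(r_1,r_2,r_3,r_4)$ of \cite{Chh} has weights alternating between $r_1,r_3$ on the vertical lines of $\Z^2$ and between $r_2,r_4$ on the horizontal lines.

\begin{coro}\label{cor:flipped}
Let $\lambda=(\lambda_1,\lambda_2)\ne0$. Under $\mu_f(1,1-\lambda_1\varepsilon,1-\lambda_2\varepsilon,1)$, the field $x\mapsto h(x/\varepsilon)$ converges in law to $x\mapsto\Phi(|\lambda|x/2)$ as $\varepsilon\to0$. For distinct $x_j$, for any faces $f_j^\varepsilon$ with $\varepsilon f_j^\varepsilon\to x_j$, and for $|\mathrm{Re}\,\alpha_j|<1/2$,
\[
\E\prod_je^{2\pi i\alpha_jh(f_j^\varepsilon)}=\Big(\frac{|\lambda|\varepsilon}{4\sqrt2}\Big)^{\sum_j\alpha_j^2}\Big(\tau\big(\tfrac12|\lambda|x;\alpha\big)+o(1)\Big).
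\]
\end{coro}

\subsection{Related Results and Motivating Remarks}

Kenyon \cite{Ken} proved that the height of uniform dominos converges to the Gaussian free field. For the flipped model with $\lambda_1=\lambda_2$, Mason \cite{Mas} showed that the two-point function converges to that of $\Phi$, for a class of test functions. Berestycki and Haunschmid-Sibitz \cite{BH} conjectured a sine-Gordon limit in domains.

The closest work to Theorem \ref{thm:field} is by Berestycki, Mason and Rey \cite{BMR}. They prove that conjecture, under assumptions on the drift, for isoradial superpositions in bounded Temperleyan domains. They allow a boundary and a variable mass, which we do not. On the other hand, we need no isoradial or spanning tree structure, and the spectral curve may have any genus.

Exponentials of the height at single faces are called \emph{electric correlators}. Dub\'edat \cite{Dub} found their asymptotics for critical isoradial dimers. In the continuum, Bauerschmidt, Mason and Webb \cite{BMW} identified the neutral correlation functions of the exponentials of $\varphi$ with the tau functions of Sato, Miwa and Jimbo, in the form given by Palmer \cite{Pal}. This explains the notation $\tau$, although we do not use their theorem. To our knowledge, Theorem \ref{thm:electric} is new even for the square grid.

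Our proof uses several known ideas. Determinants of the form \eqref{eq:tau} are familiar from the transfer matrix approach to the Ising model and from \cite{Pal}. The localization arguments of Section \ref{sec:window} are modelled on the theory of Toeplitz operators with discontinuous symbols \cite{BS}. A related transition for scalar Toeplitz determinants is analysed in \cite{CIK}. The spectrum computed in the Appendix is known from the XY chain \cite{IJK}. The main new step is a resolvent bound for a non-self-adjoint block Toeplitz operator, uniform as the hole closes. We obtain it from the reality of the zeros of dimer partition functions on an annulus.

We do not treat the boundary lines $\mathrm{Re}\,\alpha_j=\pm1/2$, or the liquid measures just outside the hole.

\subsection{Overview of the Paper}

Section \ref{sec:setup} collects the results that we quote and describes the limiting node. Section \ref{sec:line} gives exact formulas for the height at fixed weights. Section \ref{sec:window} takes the scaling limit and proves the results above. The Appendix solves a model Toeplitz problem.

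\section{Setup}\label{sec:setup}

\subsection{Local Probabilities and Notation}

An edge $e$ has white end $w_e$ and black end $b_e$. Let $K$ be a real periodic Kasteleyn matrix, and write $K(e)=K(w_e,b_e)$. For $w,b$ in a fundamental domain and $p\in\C^2$, put
\[
\hat K(p)_{wb}=\sum_{b'\in b+\Gamma}K(w,b')e^{ip\cdot(b'-w)} .
\]
Up to a factor without zeros, $\det\hat K$ is the characteristic polynomial. The amoeba is the set of $B\in\R^2$ such that $\det\hat K(p-iB)=0$ for some real $p$. Multiplying the weights by $e^{B\cdot(b_e-w_e)}$ translates the amoeba, so we may assume that a given hole contains the origin. Then
\[
K^{-1}(b,w)=\int\hat K(p)^{-1}_{bw}\,e^{ip\cdot(b-w)}\frac{dp}{(2\pi)^2},
\]
with the integral over a period cell centred at $0$, and $K^{-1}$ decays exponentially. We quote the following facts.

\begin{enumerate}
\item[(F1)] The measure of the hole is determinantal with kernel $L(e,e')=K(e)K^{-1}(b_e,w_{e'})$. It is a Gibbs measure, and height differences have bounded variance \cite{KOS}.
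\item[(F2)] Its tail $\sigma$-field is trivial \cite[Chapters 8 and 9]{She}.
\item[(F3)] The spectral curve is a Harnack curve \cite{KOS,MR}. In particular, the boundary of a hole is the image of a real oval. Every singular point is an isolated real node, and is the only point of the curve above its image in the amoeba.
\end{enumerate}

By (F1), the map $y\mapsto h(f+y)-h(f)$ on $\Gamma$ is a bounded cocycle with values in $L^2$, hence a coboundary. This gives the stationary version of $h$. The decay of $L$ makes the measure mixing of all orders, so heights in far apart regions are asymptotically independent. As height differences are deterministic modulo $\Z$, it also follows that each height lies in a coset of $\Z$.

\subsection{Amoebas and the Limiting Node}

The limits in our theorems will not depend on the choice of a subsequence, so we pass to subsequences freely.

\begin{lemma}\label{lem:node}
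After translating the amoebas by convergent vectors and changing the Kasteleyn signs, we have $0\in\cG_k$ and, up to an overall sign,
\begin{equation}\label{eq:det}
\det\hat K_k(p)=F_k(0)+q_k(p)+O(|p|^3).
\end{equation}
Here $F_k(0)>0$ tends to zero, and the quadratic forms $q_k$ converge to a positive definite form $q$. The only real zero of $\det\hat K_\infty$ in the period cell is $p=0$, and $\dim\ker\hat K_\infty(0)=2$.
\end{lemma}

\begin{proof}
By (F3), the signs can be chosen so that the real function $F_k(B)=\det\hat K_k(-iB)$ vanishes on $\partial\cG_k$. It does not vanish in $\cG_k$, and it has a critical point there, which we take as the origin. Then $F_\infty$ and its gradient vanish at $0$. By (F3) this point is an isolated real node, so the Hessian is definite and there is no other zero on the torus. This gives \eqref{eq:det}. The sign of $F_k(0)$ is as stated because $F_k$ has zeros near $0$.

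Since $q\ne0$, the kernel has dimension at most two. Suppose that it has dimension one. Then $\adj\hat K_\infty(0)_{bw}=u(b)v(w)$ for nonzero right and left null vectors $u,v$. By \eqref{eq:det},
\[
\mu_k(e)=K_k(e)\,\adj\hat K_k(0)_{b_ew_e}\int\frac{dp}{(2\pi)^2\det\hat K_k(p)}+O(1),
\]
and the integral diverges as $k\to\infty$. Hence $u(b_e)v(w_e)=0$ for every edge. Let $G_u$ consist of the edges of $G/\Gamma$ with $u(b_e)\neq0$, and $G_v$ of those with $v(w_e)\ne0$. These two subgraphs have no common vertex.

Suppose the cycles of $G_u$ do not span the real homology of the torus. Then there are $p\ne0$ and a periodic function $\psi$ with $p\cdot(b_e-w_e)=\psi(b_e)-\psi(w_e)$ on $G_u$. The vector $e^{-is\psi}u$ then lies in $\ker\hat K_\infty(sp)$ for all real $s$, although the zero at $0$ is isolated. So the cycles of $G_u$ span, and likewise those of $G_v$. But two cycles with independent homology classes on a torus must meet. This is a contradiction.
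\end{proof}

The hole $\cG_k$ is thus asymptotic to the ellipse $\{q<F_k(0)\}$. With the normalization of Section \ref{sec:overview} we have $q(p)=\kappa|p|^2$ and $F_k(0)\sim\kappa\e^2$. In particular $|\det\hat K_k(p)|\asymp\e^2+|p|^2$ on the period cell.

\subsection{The Sine-Gordon Field}

Let $\sigma_1,\sigma_2$ be the Pauli matrices and $\gamma(p)=p_1\sigma_1+p_2\sigma_2$. Let $S(x-x')$ be the kernel of the operator $S$ with symbol $(1+i\gamma(p))^{-1}$. It is $O(1/|x|)$ at the origin and decays exponentially. For a vector field $A$, write $\rot A=\partial_2A_1-\partial_1A_2$. In this notation, Theorems 1.1 and 1.3 of \cite{BW} give the following.

\begin{enumerate}
\item[(F4)] The field $\Phi$ is centred. Its covariance is the Fourier multiplier
\[
\frac1\pi\int_0^1\frac{u(1-u)\,du}{1+u(1-u)|p|^2}.
\]
For smooth compactly supported $A$ and $l\geq3$, the $l$-th cumulant of $\Phi(\rot A)$ is $(-1)^{l-1}(l-1)!\,\tr(\gamma(A)S)^l$. If $A$ and $A'$ have disjoint supports, the covariance of $\Phi(\rot A)$ and $\Phi(\rot A')$ is $-\tr(\gamma(A)S\gamma(A')S)$.
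\end{enumerate}
The traces are absolutely convergent integrals. Young's inequality bounds the $l$-th cumulant by $C^ll!$. Thus $\Phi(\rot A)$ is determined by its moments and has a real analytic characteristic function.

We now define $\tau$. Choose disjoint rays $x_j+\R_+\hat t_j$ whose unit directions $\hat t_j$ are pairwise non-parallel. They can be chosen in lattice directions: take rays pointing away from a generic point and perturb them. Let $n_j$ be the unit normal on the right of $\hat t_j$. On $L^2(\R;\C^2)$ the operator
\[
H_j=\gamma(n_j)\big(1+\gamma(\hat t_j)\partial_u\big)
\]
is self-adjoint, and $H_j^2=1-\partial_u^2$. Let $\cP_j$ be its positive spectral projection, and let $\mathcal T_j$ be the compression of $\cP_j$ to $\R_+$. Throughout the paper we write
\[
\beta_j=2\pi i\alpha_j,\qquad c_j=e^{\beta_j}-1 .
\]
For $|\mathrm{Re}\,\alpha_j|<1/2$, the function $1+c_j\lambda$ has no zero in $[0,1]$. On $\bigoplus_jL^2(\R_+;\C^2)$, let $\mathcal R=\bigoplus_jc_j(1+c_j\mathcal T_j)^{-1}$. Let $\mathcal B$ have zero diagonal blocks, and off-diagonal kernels
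\[
\mathcal B_{ij}(u,u')=S(x_i+u\hat t_i-x_j-u'\hat t_j)\,\gamma(n_j).
\]
This operator is Hilbert--Schmidt, and we set
\begin{equation}\label{eq:tau}
\tau(x;\alpha)={\det}_2(1+\mathcal R\mathcal B).
\end{equation}
By \eqref{eq:ident} and analyticity in $\alpha$, this does not depend on the rays.

\section{The Height along a Line}\label{sec:line}

In this section the weights and the hole are fixed. Let $\ell$ be a line that misses the vertices, directed along a primitive vector $t\in\Gamma$. Let $\hat t=t/|t|$ and let $n$ be the right unit normal. For an edge crossing $\ell$, put $s(e)=\sgn\, n\cdot(b_e-w_e)$. Set $\eta_e=\one_e$ if $s(e)=1$, and $\eta_e=1-\one_e$ otherwise. If $y$ precedes $y'$ on $\ell$, then $h(y)-h(y')$ is the sum of $\eta_e-\E\eta_e$ over the edges crossing $[y,y']$.

Let $\pi_\pm$ be the coordinate projections onto $\{s=\pm1\}$, and put $\Pi=sL+\pi_-$. By (F1), for any finite set of edges with assigned signs,
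\begin{equation}\label{eq:gen}
\E\prod_ez_e^{\eta_e}=\det\big(1+(z-1)\Pi\big).
\end{equation}
Fix a point $y\in\ell$ inside a face, and cut $\ell$ at the points $y+\Z t$. If $d$ edges cross each piece, then $\Pi$ is a convolution operator on $\ell^2(\Z;\C^d)$ with a symbol $\Pi(\theta)$. We write $T_I$ for its compression to an interval $I$, and put $T_N=T_{[0,N)}$ and $T=T_{[0,\infty)}$.

\begin{lemma}\label{lem:proj}
We have $\Pi^2=\Pi$. Suppose that $Ku=0$, and put $\mathcal Cu(e)=s(e)K(e)u(b_e)$. If $u$ is bounded on the right of $\ell$, then $\Pi\mathcal Cu=\mathcal Cu$. If $u$ is bounded on the left, then $\Pi\mathcal Cu=0$.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator of the left side. The commutator $[\chi,K]$ has the entries $s(e)K(e)$ on the edges crossing $\ell$, and no others. The identity $K^{-1}[\chi,K]K^{-1}=K^{-1}\chi-\chi K^{-1}$ therefore gives $LsL=L\pi_+-\pi_-L$. Expanding $\Pi^2$ now yields $\Pi$.

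If $Ku=0$, then $[\chi,K]u=K(1-\chi)u=-K\chi u$. Apply $K^{-1}$ to the expression in which $K$ acts on a bounded function. This gives $sL\mathcal Cu=\pi_+\mathcal Cu$ in the first case, and $sL\mathcal Cu=-\pi_-\mathcal Cu$ in the second.
\end{proof}

The projection $\Pi$ is not orthogonal in general. Its compressions nevertheless have real spectrum.

\begin{lemma}\label{lem:real}
The eigenvalues of $T_N$ lie in $[0,1]$.
\end{lemma}

\begin{proof}
Consider first a finite planar bipartite graph with positive weights and a perfect matching, and a segment crossing $a$ of its edges. We claim that the generating polynomial of $\sum\eta_e$ has only real nonpositive zeros. This is contained in \cite[Theorem 1.1]{Pyl}. We include a short derivation from total positivity, a tool also used in \cite{KOS}.

Cut the sphere along the segment. This gives a graph in a disc with boundary half-edges $1,\dots,a,a',\dots,1'$ in cyclic order. Its partition functions with prescribed boundary states are the Pl\"ucker coordinates $\Delta$ of a point of the totally nonnegative Grassmannian $Gr_{\ge0}(a,2a)$ \cite[Section 4]{Lam}. Up to a constant, our polynomial is $\sum_J\Delta_{J\cup(J^c)'}z^{|J|}$. At a totally positive point, this sum is a positive multiple of $\det(1+zM)$ for a totally positive matrix $M$ \cite[Section 3]{Pos}. Such a matrix has positive eigenvalues, by the Gantmacher--Krein theorem. Totally positive points are dense, so the claim follows from Hurwitz's theorem.

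Now condition the Gibbs measure on the configuration outside a large disc. The claim applies to the conditional generating polynomial. By (F2), that polynomial converges almost surely to $\det(1+(z-1)T_N)$ as the disc grows. So this determinant has no zeros outside $(-\infty,0]$, which proves the lemma.
\end{proof}

Hence $\Delta_N=h(y)-h(y+Nt)$ has the law of a centred sum of independent Bernoulli variables. Its variance is bounded, so its exponential moments are bounded in $N$. By mixing, $h(y)$ has all exponential moments, and
\[
\E e^{\beta\Delta_N}\to\E e^{\beta h(y)}\,\E e^{-\beta h(y)}.
\]
By Hurwitz's theorem, $\E e^{\beta h(y)}\ne0$ for $|\mathrm{Im}\,\beta|<\pi$.

For such $\beta$, the function
\[
g_\beta(\lambda)=\log\big(1+(e^\beta-1)\lambda\big)-\beta\lambda
\]
is holomorphic near $[0,1]$ and vanishes at $0$ and $1$. Fix a compact convex set of values of $\beta$ in this strip, containing $0$. Fix also a contour around $[0,1]$ on and inside which all these $g_\beta$ are holomorphic.

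\begin{lemma}\label{lem:exact}
Take lines as above through points $y_1,\dots,y_m$, with pairwise non-parallel directions $t_j$, such that no edge crosses two of the rays $y_j+\R_+t_j$. Suppose that for each line $(T_N-\lambda)^{-1}$ is uniformly bounded for large $N$ and for $\lambda$ on or outside the contour. Then
\begin{equation}\label{eq:exact}
\frac{\E\prod_je^{\beta_jh(y_j)}}{\prod_j\E e^{\beta_jh(y_j)}}={\det}_2(1+RB),\qquad \log\E e^{\beta h(y)}=\tr g_\beta(T).
\end{equation}
Here $R=\bigoplus_jc_j(1+c_jT^{(j)})^{-1}$, and $B$ is the part of $sL$ that connects distinct rays.
\end{lemma}

\begin{proof}
The operators $T_N$ and their adjoints converge strongly. By the hypothesis, so do their resolvents.

Apply \eqref{eq:gen} to the first $N$ pieces of each ray and factor out the diagonal blocks. This gives the first identity with $h(y_j)-h(y_j+Nt_j)$ in place of $h(y_j)$, and with truncated operators. We may write $\det_2$ for $\det$ because $RB$ has zero diagonal blocks. As $N\to\infty$ the far endpoints become independent, and their contributions cancel from the ratio. The right side converges because $B$ is Hilbert--Schmidt.

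For the second identity, differentiation of \eqref{eq:gen} gives, for $M<N$,
\[
\frac{\E[\Delta_Me^{\beta\Delta_N}]}{\E e^{\beta\Delta_N}}=\tr\big(\one_{[0,M)}\,\partial_\beta g_\beta(T_N)\big).
\]
Let $N\to\infty$ and then $M\to\infty$. By mixing, the left side tends to $\partial_\beta\log\E e^{\beta h(y)}$. Write $X_{+-}=\one_{[0,\infty)}X\one_{(-\infty,0)}$, and similarly for the other signs. Then $T-T^2=\Pi_{+-}\Pi_{-+}$ is trace class. So the right side tends to $\tr\partial_\beta g_\beta(T)$. It remains to integrate in $\beta$.
\end{proof}

\section{Scaling Window}\label{sec:window}

\subsection{The Inverse Kasteleyn Matrix}

\begin{lemma}\label{lem:green}
Along a subsequence, there are periodic row vectors $U(b)$ and column vectors $V(w)$ in $\C^2$ with the following properties.
\begin{enumerate}
\item[(a)] Locally uniformly in complex $p$ with $p\cdot p\neq-1$,
\[
\e\hat K_k(\e p)^{-1}_{bw}\to U(b)(1+i\gamma(p))^{-1}V(w).
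\]
\item[(b)] For every $l$, we have $|K_k^{-1}(b,w)|\le C_l(1+|b-w|)^{-1}(1+\e|b-w|)^{-l}$.
\item[(c)] If $\e(b-w)\to x\ne0$, then $\e^{-1}K_k^{-1}(b,w)-U(b)S(x)V(w)\to0$.
\item[(d)] The matrices $J(e)=K_\infty(e)V(w_e)U(b_e)$ sum to zero at every vertex, and
\[
\sum_{e\in G/\Gamma}p\cdot(b_e-w_e)\,J(e)=\gamma(p).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose real bases in which $\hat K_\infty(0)=0_2\oplus1$. Let $\Sigma_k(p)$ be the Schur complement of the second block of $\hat K_k(p)$. Then
\[
\Sigma_k(p)=M_k+i\Lambda_k(p)+O(|p|^2),
\]
where $M_k\to0$ is a real $2\times2$ matrix and $\Lambda_k$ is a real linear map. The functions $\det\Sigma_k$ and $\det\hat K_k$ differ by a convergent factor without zeros near $0$. By \eqref{eq:det}, $\det\Lambda_\infty(p)$ is a nonzero multiple of $|p|^2$, and both $\det\Sigma_k$ and its gradient are $O(\e^2)$ at $0$.

The quadratic form $\det$ on real $2\times2$ matrices has signature $(2,2)$. It is definite on the plane $\Lambda_\infty(\R^2)$, and hence also on its orthogonal complement. The bound on the gradient says that the component of $M_k$ in $\Lambda_k(\R^2)$ is $O(\e^2)$. The bound on $\det M_k$ then says that the other component is $O(\e)$. So along a subsequence,
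\[
\e^{-1}\Sigma_k(\e p)\to M+i\Lambda_\infty(p),\qquad\det\big(1+iM^{-1}\Lambda_\infty(p)\big)=1+|p|^2.
\]
Thus $M^{-1}\Lambda_\infty(p)$ is traceless with square $|p|^2$. It is therefore conjugate to $\gamma(p)$ by a matrix independent of $p$. The block inversion formula gives (a). It also shows that $\hat K_\infty(0)U=0$, that $V\hat K_\infty(0)=0$, and that $V\,(p\cdot\nabla\hat K_\infty(0))\,U=i\gamma(p)$. These three identities are (d).

We have shown that $\adj\hat K_k(p)=O(\e+|p|)$. With \eqref{eq:det}, this gives
\[
|\partial^j\hat K_k(p)^{-1}|\le C_j(\e+|p|)^{-1-|j|}
\]
on the period cell. If $\e|b-w|\geq1$, repeated integration by parts gives (b). Otherwise we cut the integral smoothly at $|p|=(1+|b-w|)^{-1}$ and integrate by parts twice in the outer region. For (c), integrate by parts twice and replace $p$ by $\e p$. The integrand is then dominated by $C(1+|p|)^{-3}$, and converges by (a).
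\end{proof}

\subsection{The Averaged Height}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Write $h_k(f)=\int h(x/\e)f(x)\,dx$. Integration by parts gives the exact formula
\[
h_k(\rot A)=\sum_ea(e)\big(\one_e-\mu_k(e)\big),\qquad a(e)=\int_{\e w_e}^{\e b_e}A\cdot dx .
\]
Here $a=O(\e)$, and $a$ is supported on $O(\e^{-2})$ edges.

By (F1), $\E_k\exp\sum a(e)\one_e=\det(1+(e^a-1)L)$. For $l\ge3$, the $l$-th cumulant is therefore $(-1)^{l-1}(l-1)!\tr(aL)^l$ plus multiples of the traces $\tr(a^{l_1}L\cdots a^{l_j}L)$ with $j<l$ and $\sum l_i=l$. The cyclic product $\prod_{i=1}^j|x_i-x_{i+1}|^{-1}$ is locally integrable for $j\ge3$. So by Lemma \ref{lem:green}(b), these extra traces are $O(\e^{l-j})$ for $j\geq3$, and they are $O(\e^{l-2}|\log\e|)$ for $j\le2$.

The same bound allows dominated convergence in the main term. By Lemma \ref{lem:green}(c), this term is asymptotic to
\[
\sum_{e_1,\dots,e_l}\tr\prod_i\e\,a(e_i)J(e_i)\,S\big(\e(b_{e_i}-w_{e_{i+1}})\big),
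\]
once the sum is kept away from the diagonals. By Lemma \ref{lem:green}(d), the sum of $\e a(e)J(e)$ over a cell is $\e^2(\gamma(A)+o(1))$. Hence $\tr(aL)^l\to\tr(\gamma(A)S)^l$. The same computation gives the covariance in (F4) for fields with disjoint supports.

Next let $\mathsf C_k(x,x')$ be the covariance of $h(x/\e)$ and $h(x'/\e)$. Consider the line through these two points, and the two disjoint rays in it that start from them. By mixing, $\mathsf C_k(x,x')$ is the sum of the terms $\pm L(e,e')L(e',e)$ over edges $e$ crossing one ray and $e'$ crossing the other. Lemma \ref{lem:green}(b) gives, almost everywhere,
\begin{equation}\label{eq:cov}
|\mathsf C_k(x,x')|\le C\log\big(2+|x-x'|^{-1}\big)\,(1+|x-x'|)^{-3}.
\end{equation}
Let $D$ be the difference between a weak limit point of $\mathsf C_k$ in $L^2_{\rm loc}$ and the covariance kernel of $\Phi$. We have just seen that $\nabla_x\nabla_{x'}D=0$ off the diagonal. Also $D\to0$ as $|x-x'|\to\infty$. Hence $D=0$, and all covariances converge.

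Every smooth compactly supported $f$ of integral zero has the form $\rot A$. So $h_k(f)\to\Phi(f)$ in moments and in law for such $f$. By \eqref{eq:cov} and (F4), both $h_k(f)$ and $\Phi(f)$ have variance at most $C\|f\|_2^2$. For general $f$, subtract $(\int f)\rho_r$ and let $r\to\infty$; since $\|\rho_r\|_2\to0$, convergence in law follows. Finally, \eqref{eq:cov} bounds the expected square of each local $H^{-s}$ norm, for all $s>0$. This gives tightness.
\end{proof}

\subsection{The Projection near the Node}

Fix a line $\ell$ as in Section \ref{sec:line}, and let $\Pi_k(\theta)$ be its symbol for the weights $\nu_k$. For $\theta\ne0$ it converges to a projection $\Pi_\infty(\theta)$, computed from $K_\infty$. Let $H(\xi)=\gamma(n)(1+i\xi\gamma(\hat t))$, and let $\cP(\xi)$ be its positive spectral projection.

Define $\cU:\C^2\to\C^d$ to have rows $s(e)K_\infty(e)U(b_e)$, and $\cV:\C^d\to\C^2$ to have columns $V(w_e)$. Then $\cV\cU=\sum s(e)J(e)$ is the flux of $J$ through one period of $\ell$. By Lemma \ref{lem:green}(d), this flux is the same for all parallel lines, and averaging over them gives $\cV\cU=|t|\gamma(n)$. So
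\[
\cU^\dagger:=|t|^{-1}\gamma(n)\cV\quad\text{satisfies}\quad\cU^\dagger\cU=1 .
\]

We compare $\Pi_k$ with the orthogonal projection
\begin{equation}\label{eq:model}
Q_\delta(\theta)=\frac12\begin{pmatrix}1&\psi_\delta\\ \overline{\psi_\delta}&1\end{pmatrix},\qquad\psi_\delta(\theta)=\frac{1-e^{-\delta+i\theta}}{|1-e^{-\delta+i\theta}|}.
\end{equation}
Call a sequence of smooth matrix functions $D_k$ on the circle \emph{mild} if it converges pointwise and
\[
|D_k^{(j)}(\theta)|\le C(\e+|\theta|)^{1-j}\qquad(j=0,1,2,\quad|\theta|\le\pi).
\]
A mild sequence converges uniformly to a continuous function that vanishes at $0$.

\begin{lemma}\label{lem:symbol}
Along a subsequence, there are numbers $\delta_k\sim|t|\e$, invertible matrices $W_k$ with an invertible limit, and a constant orthogonal projection $\Pi'$ on $\C^{d-2}$, such that
\[
D_k=\Pi_k-\tilde Q_k\quad\text{is mild, where}\quad\tilde Q_k=W_k(Q_{\delta_k}\oplus\Pi')W_k^{-1}.
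\]
The limit $\Pi^0(\xi)=\lim_k\Pi_k(\e|t|\xi)$ satisfies $\Pi^0(\xi)\,\cU=\cU\,\cP(\xi)$.
\end{lemma}

\begin{proof}
Away from $\theta=0$ everything converges smoothly, so we work near $0$. Complete $t$ to a basis $t,t'$ of $\Gamma$ with $n\cdot t'>0$, and use the coordinates $\theta=p\cdot t$ and $\phi=p\cdot t'$. Then
\[
\Pi_k(\theta)_{ee'}=(\pi_-)_{ee'}+s(e)K_k(e)\int_{-\pi}^{\pi}\hat K_k(p)^{-1}_{b_ew_{e'}}e^{ip\cdot(b_e-w_{e'})}\frac{d\phi}{2\pi}.
\]
For $\theta$ in a small fixed disc, $\det\hat K_k$ has exactly two small zeros $\phi_\pm(\theta)$. For real $\theta$ they satisfy $\pm\mathrm{Im}\,\phi_\pm>0$. The discriminant $(\phi_+-\phi_-)^2$ has two small zeros. They come from the two extreme values of $B\cdot t$ on $\partial\cG_k$, and by \eqref{eq:det} this oval is within $O(\e^2)$ of a centred ellipse. So, up to a convergent holomorphic factor without zeros, $\phi_+-\phi_-$ equals
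\[
\omega(\theta)=\sqrt{(\theta-i\delta^+)(\theta+i\delta^-)},\qquad\delta^\pm\sim|t|\e,\qquad\delta^+-\delta^-=O(\e^2).
\]
Put $\delta=\delta_k=\omega(0)>0$.

Let $R_\pm$ be the contributions of small positively oriented circles around $\phi_\pm$ to the integral above. Move the contour above $\phi_+$, onto a fixed semicircle. This shows that $\Pi_k-R_+$ is holomorphic and convergent in a fixed disc. The same holds for $R_++R_-$ and for $\mathsf N=\omega(R_+-R_-)$, since they are given by integrals over a fixed circle enclosing both zeros. Thus
\[
2\Pi_k-1=Z(\theta)+\mathsf N(\theta)/\omega(\theta),
\]
with $Z$ and $\mathsf N$ holomorphic and convergent.

The columns of $R_\pm$ have the form $\mathcal Cu_\pm$, where $u_\pm$ are Bloch solutions of $K_ku=0$ that decay on the right and on the left respectively. Lemma \ref{lem:proj} gives
\[
(2\Pi_k-1)(R_+-R_-)=R_++R_-,\qquad(2\Pi_k-1)^2=1.
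\]
Since $\omega$ is not meromorphic in the disc, we may separate the parts that are even and odd in $\omega$. We obtain
\begin{equation}\label{eq:alg}
Z\mathsf N=\mathsf NZ=0,\qquad E:=1-Z^2=\mathsf N^2/\omega^2 .
\end{equation}
In particular $ZE=0$, so $E$ is a projection.

For $p=\xi\hat t+\zeta n$ we have $(1+i\gamma(p))^{-1}=(H(\xi)+i\zeta)^{-1}\gamma(n)$. Taking residues in Lemma \ref{lem:green}(a) therefore gives
\[
(R_+-R_-)(\e|t|\xi)\to\cU\,\sgn H(\xi)\,\cU^\dagger .
\]
So $X=\mathsf N(0)/\delta$ converges, and $E(0)=X^2$ tends to the rank two projection $\cU\cU^\dagger$. By \eqref{eq:alg}, the limit of $Z(0)$ annihilates the range of $\cU$. This proves the formula for $\Pi^0$.

Put $Y=\mathsf N'(0)$. The Taylor coefficients of \eqref{eq:alg} at $0$ show that
\[
XY+YX,\qquad Y^2-E(0),\qquad Z(0)Y,\qquad YZ(0)
\]
are all $O(\e)$. Compress $Y$ to the range of $E(0)$, replace it by $(Y-XYX)/2$, and normalize its square, which is now a scalar. These steps change $Y$ by $O(\e)$. Afterwards, $X$ and $Y$ are anticommuting involutions on the range of $E(0)$, and $Z(0)$ is an involution on its kernel. So there are convergent bases $W_k$ in which
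\[
X=\sigma_1\oplus0,\qquad Y=\sigma_2\oplus0,\qquad Z(0)=0\oplus(2\Pi'-1).
\]
Near $\theta=0$, Taylor's formula shows that both $2\Pi_k-1$ and $2\tilde Q_k-1$ differ from
\[
Z(0)+\frac{\delta X+\theta Y}{\sqrt{\delta^2+\theta^2}}
\]
by terms obeying the mild bounds.
\end{proof}

We can now prove the key estimate.

\begin{lemma}\label{lem:resolvent}
For every closed set $\mathcal K\subset\C$ disjoint from $[0,1]$, the resolvents $(T_N-\lambda)^{-1}$ of the compressions of $\Pi_k$ are bounded uniformly for $\lambda\in\mathcal K$ and for all sufficiently large $k$ and $N$.
\end{lemma}

\begin{proof}
The symbols are uniformly bounded, so we may take $\mathcal K$ compact. After conjugation we may assume $W_k=1$. Define
\[
\mathsf G=\Pi_\infty^*\Pi_\infty+(1-\Pi_\infty)^*(1-\Pi_\infty).
\]
The two limits $\Pi_\infty(0\pm)$ are orthogonal projections. So $\mathsf G$ is continuous and positive definite on the whole circle, with $\mathsf G(0)=1$. Also $\mathsf G\Pi_\infty=\Pi_\infty^*\mathsf G$. Lemma \ref{lem:symbol} implies that $\mathsf G\Pi_k-\Pi_k^*\mathsf G\to0$ uniformly: near $0$ the matrix $\Pi_k$ is almost Hermitian and $\mathsf G$ is almost $1$, and elsewhere $\Pi_k\to\Pi_\infty$. Writing $\|u\|_{\mathsf G}^2=\langle\mathsf Gu,u\rangle$, we get
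\[
\langle\mathsf Gu,(\Pi_k-\lambda)u\rangle=(1-\lambda)\|\Pi_ku\|_{\mathsf G}^2-\lambda\|(1-\Pi_k)u\|_{\mathsf G}^2+o(1)\|u\|^2 .
\]
For $\lambda\in\mathcal K$ and large $k$, the modulus of the right side is at least $c\|u\|^2$.

If $u$ is supported in an interval $I$, the left side equals
\[
\langle\one_I\mathsf Gu,(T_I-\lambda)u\rangle+\langle\one_{I^c}\mathsf Gu,\Pi_ku\rangle.
\]
Approximating $\mathsf G$ uniformly by a trigonometric polynomial, we obtain
\begin{equation}\label{eq:apriori}
\|u\|\le C\|(T_I-\lambda)u\|+C\|\one_{\partial I}u\| .
\end{equation}
Here $\partial I$ is the set of sites within a fixed distance of the endpoints of $I$. The estimate holds for all intervals and all large $k$, including $k=\infty$.

Let $T^\pm_\infty$ be the compressions of $\Pi_\infty$ to the two half-lines. By \eqref{eq:apriori}, the operators $T_\infty^\pm-\lambda$ are semi-Fredholm on the connected set $\C\setminus[0,1]$. They are invertible for large $\lambda$. By the analytic Fredholm theorem, they are invertible outside a discrete subset $\mathcal X$ of $\C\setminus[0,1]$.

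Suppose first that $\mathcal K$ avoids $\mathcal X$, and that the lemma fails. Then there are unit vectors $u$ with $(T_N-\lambda)u\to0$, along a sequence on which $k,N\to\infty$ and $\lambda$ converges. By \eqref{eq:apriori}, these vectors keep a positive mass near one endpoint. Translate that endpoint to the origin. Since $\Pi_k^*\to\Pi_\infty^*$ strongly, a weak limit point is a nonzero null vector of $T_\infty^+-\lambda$ or of $T_\infty^--\lambda$. This is a contradiction.

In particular, the bound holds on a small circle around each point of $\mathcal X$. By Lemma \ref{lem:real}, $(T_N-\lambda)^{-1}$ is holomorphic inside that circle. The maximum principle extends the bound to the enclosed disc, which proves the lemma for every $\mathcal K$.
\end{proof}

Let $T^k$ denote the compression of $\Pi_k$ to $[0,\infty)$. Letting $N\to\infty$ shows that the resolvents of $T^k$ obey the same bound. As $k\to\infty$, they and their adjoints converge strongly to those of $T^\infty$. Moreover, Lemma \ref{lem:exact} applies for large $k$.

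\subsection{Heights of Single Faces}

We treat the two formulas in \eqref{eq:exact} in turn.

\begin{lemma}\label{lem:ratio}
In the setting of Theorem \ref{thm:electric}, locally uniformly in $\alpha$,
\[
\frac{\E_k\prod_je^{\beta_jh(f_j+y_j^k)}}{\prod_j\E_ke^{\beta_jh(f_j)}}\to\tau(x;\alpha).
\]
\end{lemma}

\begin{proof}
Choose the rays in \eqref{eq:tau} in lattice directions $t_j$. Fix a generic point of $f_j$, translate it by $y_j^k$, and apply Lemma \ref{lem:exact} to the resulting points. Identify sequences on the $j$-th ray with step functions of step $\e|t_j|$, and extend the operators $T^k$ and $B$ by zero on the orthogonal complement.

By Lemma \ref{lem:green}(b),(c), the block $B_{ij}$ converges in Hilbert--Schmidt norm to $\cU_i\mathcal B_{ij}\cU_j^\dagger$. By Lemma \ref{lem:symbol}, the operator $T^k$ of the $j$-th ray converges strongly to the compression $T_j^0$ of the Fourier multiplier $\Pi_j^0$ to $\R_+$. This compression is similar to a self-adjoint operator with spectrum in $[0,1]$, and $T_j^0\cU_j=\cU_j\mathcal T_j$.

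By Lemma \ref{lem:resolvent}, the operators $R$ are uniformly bounded. They therefore converge strongly, to an operator $R^0$ with $\cU^\dagger R^0\cU=\mathcal R$. Hence $RB$ converges in Hilbert--Schmidt norm, and
\[
{\det}_2(1+RB)\to{\det}_2(1+R^0\cU\mathcal B\cU^\dagger)={\det}_2(1+\mathcal R\mathcal B).
\]
The bounds are locally uniform in $\alpha$, so Vitali's theorem gives locally uniform convergence.
\end{proof}

Write $T(Q)$ for the compression of a symbol $Q$ to $[0,\infty)$. A subscript $xx$ denotes the diagonal block at the site $x$.

\begin{lemma}\label{lem:onepoint}
Let $\ell$ have its base point in the face $f$. Locally uniformly for $|\mathrm{Re}\,\alpha|<1/2$, we have $\e^{-\alpha^2}\E_ke^{\beta h(f)}\to C_f(\alpha)$, where
\begin{equation}\label{eq:Cf}
C_f(\alpha)=\Big(\frac{|t|}8\Big)^{\alpha^2}\exp\sum_{x\ge0}\Big(\tr g_\beta(T^\infty)_{xx}-\tr g_\beta(T(Q_0))_{xx}\Big).
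\end{equation}
\end{lemma}

\begin{proof}
If $D_k$ is mild, then $(D_k)_{+-}$ and $(D_k)_{-+}$ converge in trace norm. To see this, integrate by parts once, and once more on $|\theta|>1/|x|$. This shows that the $x$-th Fourier coefficient is $O(x^{-2}\log|x|)$ for $|x|\geq2$. So the part of the Hankel matrix with $2^l\le|x|<2^{l+1}$ has rank $O(2^l)$ and Hilbert--Schmidt norm $O(l2^{-l})$. Its trace norm is $O(l2^{-l/2})$, which is summable.

We claim that $g_\beta(T^k)-g_\beta(\tilde T)$ converges in trace norm, where $\tilde T=T(\tilde Q_k)$. We drop the index $k$ from the symbols. Write $g_\beta(\lambda)=\lambda(1-\lambda)\tilde g(\lambda)$. Then the difference equals
\[
\big(D_{+-}\Pi_{-+}+\tilde Q_{+-}D_{-+}\big)\tilde g(T^k)+(\tilde T-\tilde T^2)\big(\tilde g(T^k)-\tilde g(\tilde T)\big).
\]
Convergence in trace norm is preserved under multiplication by operators that converge strongly together with their adjoints. So the first term converges. By the resolvent identity, the second term is a contour integral of scalar multiples of
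\[
(\tilde T-\lambda)^{-1}\,\tilde Q_{+-}\,\tilde Q_{-+}D_{++}\,(T^k-\lambda)^{-1}.
\]
Here $\tilde Q_{-+}D_{++}=(\tilde QD)_{-+}-\tilde Q_{--}D_{-+}$, and the sequence $\tilde Q_kD_k$ is mild. The resolvents are controlled by Lemma \ref{lem:resolvent} and by the similarity of $\tilde T$ to a self-adjoint operator. This proves the claim, locally uniformly in $\beta$.

We compute the trace of the limit block by block. The constant conjugation by $\lim W_k$ does not change the trace of a block. The projection $\Pi'$ contributes nothing, because $g_\beta(0)=g_\beta(1)=0$. Thus
\[
\tr g_\beta(T^k)-\tr g_\beta(T(Q_{\delta_k}))
\]
converges to the sum in \eqref{eq:Cf}. Lemmas \ref{lem:exact} and \ref{lem:model} finish the proof.
\end{proof}

\subsection{Identification of the Limit}

\begin{lemma}\label{lem:ident}
Formula \eqref{eq:ident} holds.
\end{lemma}

\begin{proof}
Let $\zeta:[0,\infty)\to[0,1]$ be smooth and compactly supported, and equal to $1$ near $0$. Put
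\[
A_j(x)=n_j\int_0^\infty\rho_r(x-x_j-u\hat t_j)\,\zeta(u/N)\,du .
\]
For small $r$ these fields have disjoint supports. As $N\to\infty$, the function $\rot A_j$ tends to $\rho_r(\cdot-x_j)$ in $L^2$. By (F4), $\Phi(\rot A_j)$ then tends to $\Phi(\rho_r(\cdot-x_j))$ in $L^2$.

Near the $j$-th ray use the coordinates $x=x_j+u\hat t_j+vn_j$. Let $b(v)$ be the $v$-marginal of $\rho_r$. Then $A_j=n_j\,b(v)\chi_j(u,v)$ with $0\le\chi_j\le1$. Replace $v$ by $y=\int_{-\infty}^vb\in(0,1)$. Since $S\gamma(n_j)=(\partial_v+H_j)^{-1}$, this operator induces on $L^2(\R\times(0,1);\C^2)$ the operator $\mathsf S_j$ with kernel
\[
\mathsf S_j(y,y')=e^{-(v(y)-v(y'))H_j}\big(\cP_j-\one_{y<y'}\big).
\]
Let $\mathsf B_{ij}$, for $i\neq j$, have the kernel $S(x-x')\gamma(n_j)$, restricted to $u,u'>-Cr$. This region contains the supports of the $\chi_j$, and $\mathsf B$ is Hilbert--Schmidt.

By (F4), for small $\beta_j$ the logarithm of $\E\prod e^{\beta_j\Phi(\rot A_j)}/\prod\E e^{\beta_j\Phi(\rot A_j)}$ is
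\[
\sum_{l\ge2}\frac{(-1)^{l-1}}l\sum_{j_1,\dots,j_l\text{ not all equal}}\tr\prod_{i=1}^l\beta_{j_i}S\gamma(A_{j_i}).
\]
Summing over runs of equal indices, we obtain
\begin{equation}\label{eq:smeared}
\E\prod_je^{\beta_j\Phi(\rot A_j)}={\det}_2(1+\mathsf R\mathsf B)\prod_j\E e^{\beta_j\Phi(\rot A_j)},
\end{equation}
where $\mathsf R=\bigoplus_j\beta_j\chi_j(1+\beta_j\mathsf S_j\chi_j)^{-1}$.

We next bound $\mathsf R$ for all real $|\alpha_j|<1/2$, and drop the index $j$. In the spectral representation of $H$, the operator $\mathsf S$ is a forward or backward Volterra operator whose kernel has modulus at most one. Summing its Neumann series shows that $\tilde{\mathsf S}=(1+\beta\mathsf S/2)^{-1}\mathsf S$ has the kernel $e^{-\beta(y-y')/2}\mathsf S(y,y')$. Since $\beta$ is imaginary, $\|\tilde{\mathsf S}\|$ is at most $2/\pi$, the norm of the Volterra integration operator on $(0,1)$. Now
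\[
1+\beta\mathsf S\chi=\big(1+\tfrac12\beta\mathsf S\big)\big(1+\beta\tilde{\mathsf S}(\chi-\tfrac12)\big),\qquad\|\beta\tilde{\mathsf S}(\chi-\tfrac12)\|\le2|\alpha|<1 .
\]
So $\mathsf R$ is bounded uniformly in $N$ and $r$. By real analyticity, \eqref{eq:smeared} holds for all $\alpha\in(-1/2,1/2)^m$.

Let $N\to\infty$ and then $r\to0$. Then $\chi\to\one_{u>0}$ and $\mathsf S\to\cP-\one_{y<y'}$ strongly, so $\mathsf R$ converges strongly. Also $\mathsf B\to\iota\mathcal B\iota^*$ in Hilbert--Schmidt norm, where $\iota$ regards a function of $u$ as a function of $(u,y)$. It remains to show that $\iota^*\mathsf R\iota=\mathcal R$ for the limiting operators.

Suppose that $(1+\beta\mathsf S\chi)\psi=\iota\xi$. Differentiation in $y$ gives $\partial_y\psi=-\beta\chi\psi$. Hence
\[
\iota^*\mathsf R\iota\,\xi=\beta\int_0^1\chi\psi\,dy=(e^{\beta\chi}-1)\psi(1)=c\,\one_{u>0}\,\psi(1).
\]
The equation at $y=1$ reads $(1+c\cP\one_{u>0})\psi(1)=\xi$. Thus $\iota^*\mathsf R\iota=c(1+c\mathcal T)^{-1}$ on $\R_+$, as required.
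\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:electric}]
Lemmas \ref{lem:ratio} and \ref{lem:onepoint} give \eqref{eq:main}. The limits do not depend on the subsequence, because \eqref{eq:tau} and \eqref{eq:Cf} do not involve $U$, $V$ or $W_k$. Formula \eqref{eq:Cf} gives the stated properties of $C_f$. Lemma \ref{lem:ident} gives \eqref{eq:ident}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flipped}]
Shrink the grid by a factor of two, so that $\Gamma=\Z^2$. The characteristic polynomial is
\[
r_1r_3(z+z^{-1})+r_2r_4(w+w^{-1})-\sum_ir_i^2
\]
by \cite{Chh}. So the measure is that of the hole
\[
2r_1r_3(\cosh B_1-1)+2r_2r_4(\cosh B_2-1)<(r_1-r_3)^2+(r_2-r_4)^2 .
\]
This hole is asymptotically a disc of radius $\e\sim|\lambda|\varepsilon$, and $\nu_\infty$ is uniform. It remains to show that $C_f(\alpha)=(\sqrt2/8)^{\alpha^2}$ for uniform weights.

Take $t=(1,1)$, and let $\ell$ run between a diagonal of white vertices on its left and a diagonal of black vertices on its right. Each of these black vertices has two edges crossing $\ell$. Choose the base point so that it does not separate such a pair. Then $\Pi_\infty=\mathsf A\mathsf A'$, where $\mathsf A(e,b)=K(e)\one_{b=b_e}$ is block diagonal and $\mathsf A'(b,e)=K^{-1}(b,w_e)$. Since $g_\beta(0)=0$, the block traces in \eqref{eq:Cf} are unchanged if we replace $\mathsf A\mathsf A'$ by $\mathsf A'\mathsf A$.

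Use the gauge with weights $1$ and $i$, and momenta $p$ for the unshrunk grid. The symbol of $K$ is $K_1+K_2$, where $K_1=e^{ip_1}+ie^{-ip_2}$ and $K_2=e^{-ip_1}+ie^{ip_2}$. The symbol of $\mathsf A'\mathsf A$ is the average of $K_1/(K_1+K_2)$ over the transverse momentum. This average is
\[
\one_{|K_1|>|K_2|}=\one_{\sin(p_1+p_2)>0},
\]
which gives the discrete sine kernel of density $1/2$. When the sites are grouped in pairs, this kernel is $Q_0$ up to a diagonal unitary conjugation. So the sum in \eqref{eq:Cf} vanishes.

This covers one checkerboard class of faces. Translation by one edge preserves the uniform weights, exchanges the two classes and changes the sign of $h$. As the answer is even in $\alpha$, it holds for the other class too.
\end{proof}

\appendix
\section{}

We compute the trace for the model symbol \eqref{eq:model}. Let $a=e^{-\delta}$. Let $\mathbf K,\mathbf K'$ be the complete elliptic integrals of modulus $a$, and put $\mathsf q=e^{-\pi\mathbf K'/\mathbf K}$.

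\begin{lemma}\label{lem:model}
For $\beta=2\pi i\alpha$ with $|\mathrm{Re}\,\alpha|<1/2$,
\[
\exp\tr g_\beta(T(Q_\delta))=\frac{\sum_{j\in\Z}\mathsf q^{j^2}e^{\beta j}}{\sum_{j\in\Z}\mathsf q^{j^2}}=\Big(\frac\delta8\Big)^{\alpha^2}(1+o(1)),
\]
where the error tends to zero as $\delta\to0$, locally uniformly in $\alpha$.
\end{lemma}

\begin{proof}
The function $\psi_\delta$ has winding number zero, so $T(\psi_\delta)$ is invertible. Its polar decomposition shows that the eigenvalues of $T(Q_\delta)$ other than $0$ and $1$ are $\frac12(1\pm\sqrt{1-\varsigma_j^2})$. Here the $\varsigma_j$ are the nonzero singular values of the Hankel matrix $(\psi_\delta)_{-+}$. Hence
\[
\exp\tr g_\beta(T(Q_\delta))=\prod_j\big(1+\varsigma_j^2\sinh^2(\beta/2)\big).
\]

In the variable $z=e^{i\theta}$ we have $\psi_\delta=\sqrt{z(1-az)/(z-a)}$. Collapsing the unit circle onto the cut $[0,a]$ shows that the Hankel matrix has the entries
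\[
\int_0^ax^{i+j}\varrho(dx),\qquad\varrho(dx)=\frac1\pi\sqrt{\frac{x(1-ax)}{a-x}}\,dx\qquad(i,j\geq0).
\]
So the $\varsigma_j$ are the nonzero eigenvalues of the kernel $(1-xx')^{-1}$ on $L^2(\varrho)$. The substitution $x=a\sn^2u$ turns this into the following kernel on $L^2(0,\mathbf K)$:
\[
\frac{2a}\pi\,\frac{\sn u\,\dn u\,\sn u'\,\dn u'}{1-a^2\sn^2u\,\sn^2u'}=\frac a\pi\big(\cn(u-u')-\cn(u+u')\big).
\]
The Fourier series
\[
\cn u=\frac{2\pi}{a\mathbf K}\sum_{j\ge0}\frac{\mathsf q^{j+1/2}}{1+\mathsf q^{2j+1}}\cos\frac{(2j+1)\pi u}{2\mathbf K}
\]
diagonalizes it, and gives $\varsigma_j=2\mathsf q^{j+1/2}/(1+\mathsf q^{2j+1})$ for $j\geq0$. The first equality of the lemma is now Jacobi's triple product identity.

By Poisson summation, the ratio of sums equals
\[
\sum_je^{-\Theta(\alpha+j)^2}\Big/\sum_je^{-\Theta j^2},\qquad\Theta=\pi\mathbf K/\mathbf K'=\log(8/\delta)+o(1).
\]
For $|\mathrm{Re}\,\alpha|<1/2$, the terms with $j=0$ dominate.
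\end{proof}

\end{document}
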